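\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}

\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gbar}{\overline{\gamma}}
\newcommand{\dist}{\operatorname{dist}}
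\newcommand{\card}{\operatorname{card}}

\begin{document}

\title{A polynomial bound for the pyjama problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many rotations about the origin of the set $\{z\in\C:\dist(\Re z,\Z)<\eps\}$ are needed to cover the plane. We prove that $\eps^{-3-o(1)}$ rotations suffice, while at least $1/(2\eps)$ are necessary. This answers a question of Green and improves the triply exponential bound of Kravitz and Leng. We first use many Gaussian primes to build an exponentially large weighted family of rotations that covers every point with probability $\gg\eps$. We then apply probabilistic thinning to this family.
\end{abstract}

\maketitle

\section{Introduction}

Several covering problems in the plane ask how badly a periodic set fits together with its own rotations. One of the simplest is the \emph{pyjama problem} of Iosevich, Kolountzakis, and Matolcsi \cite{IKM07}: can finitely many rotations about the origin of a periodic family of thin stripes cover the whole plane?

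For $0<\eps<1/2$ we define the \emph{pyjama set}
\[ E_\eps := \{ z\in\C : \dist(\Re z,\Z)<\eps \}, \]
and we let $N(\eps)$ be the least $N$ for which there exist complex numbers $\omega_1,\ldots,\omega_N$ of modulus $1$ with
\[ \omega_1E_\eps\cup\cdots\cup\omega_NE_\eps=\C. \]

Malikiosis, Matolcsi, and Ruzsa \cite{MMR13} showed that there are no periodic coverings for $\eps<1/3$, and that a finite covering nevertheless exists for stripes of half-width $1/5$. Manners \cite{Man15} then proved that $N(\eps)$ is finite for every $\eps>0$, using an analogue of Furstenberg's $\times2$, $\times3$ theorem on a solenoid. His argument gave no bound, and Green included the quantitative problem in his list of open problems.

\begin{question}[{\cite[Problem~41]{Green}}]
How large is $N(\eps)$? In particular, is there a constant $C$ such that $N(\eps)\leq\eps^{-C}$ for all sufficiently small $\eps$?
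\end{question}

The best previous estimates known to us have the form
\begin{equation}\label{eq:known}
\frac{1}{2\eps}\leq N(\eps)\leq \exp\exp\exp\big(\eps^{-O(1)}\big).
\end{equation}
The lower bound holds because each rotation of $E_\eps$ has density $2\eps$. The upper bound is due to Kravitz and Leng \cite{KL25}, who made Manners's argument effective with the entropy methods of Bourgain, Lindenstrauss, Michel, and Venkatesh \cite{BLMV09}. The following theorem answers the second part of the question affirmatively.

\begin{theorem}\label{theorem:main}
For every $\kappa>0$ there exists $C_\kappa\in(0,\infty)$ such that
\[ N(\eps)\leq C_\kappa\,\eps^{-3-\kappa} \]
for all $0<\eps<1/2$.
\end{theorem}

Thus $\log N(\eps)$ has order $\log(1/\eps)$. We do not determine the exact exponent, which now lies between $1$ and $3$.

Our strategy comes from the work of Kova\v{c} and Santos Sep\v{c}i\'{c} \cite{KS26} on dense sets that avoid large copies of point configurations. They needed a small set of integers on which every polynomial with a given leading term is nearly dense modulo $1$. They proved equidistribution on a much larger set, uniformly in the free coefficients, then discretized those coefficients and passed to a random subset. As in the theory of $\eps$-nets \cite{HW87}, the size of the subset depends only logarithmically on the size of the discretization.

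In the pyjama problem the free parameter is the point $z$ to be covered. Thinning lets us work with exponentially many rotations, provided that the logarithm of their common denominator is polynomial in $1/\eps$. We can therefore use a polynomial number of Gaussian primes, whereas \cite{Man15} and \cite{KL25} use the primes above $5$ and $13$. The precise statement that we need is the following.

\begin{proposition}\label{proposition:main}
Fix $0<\kappa<1$. For every sufficiently small $\eps>0$ there exist
\begin{itemize}
\item complex numbers $\zeta_1,\zeta_2,\zeta_3$ of modulus $1$,
\item a positive integer $q$ with $\log q\leq\eps^{-2-2\kappa}$,
\item and a probability measure $\mu$ on $\{\theta\in\C: |\theta|=1,\ q\theta\in\Z[i]\}$,
\end{itemize}
such that for every $z\in\C$ we have
\begin{equation}\label{eq:hitting}
\mu\big(\{\theta : \theta\zeta_jz\in E_\eps \text{ for some } j\in\{1,2,3\}\}\big)\geq\frac{\eps}{200}.
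\end{equation}
\end{proposition}

The numbers $\zeta_j$ cannot be left out. Indeed, if $q$ is odd, $|\theta|=1$, and $q\theta\in\Z[i]$, then $\Re(\theta z)$ is half an odd integer for $z=q(1+i)/2$. We remove such rational obstructions by arranging that $\zeta_3=n(\zeta_1+\zeta_2)$ for a highly divisible integer $n$. This is the ``irrational trick'' of Manners \cite{Man15}, whose work builds on \cite{MMR13}.

Theorem~\ref{theorem:main} is reduced to Proposition~\ref{proposition:main} in Section~\ref{sec:reduction}. In Section~\ref{sec:proposition} we derive the proposition from three lemmas, which are proved in Sections~\ref{sec:minor} and~\ref{sec:major}. The first gives equidistribution unless a certain Gaussian integer is divisible by a noticeable proportion of our primes. Its proof is in the spirit of Host's argument \cite{Hos95}; see also \cite{BLMV09}. The second says that a noticeable proportion almost always means nearly all of the primes. Its use of disjoint images under many primes resembles the entropy argument of Bourgain and Lindenstrauss \cite{BL03}. The third treats the remaining, essentially rational, points by character sums, which we average over long products of primes as in Linnik's work on the least quadratic nonresidue.

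\subsection*{Notation}
We write $X\ll Y$ or $X=O(Y)$ if $|X|\leq CY$ for a constant $C$, and $X\asymp Y$ if $X\ll Y\ll X$. The parameter $\kappa$ is fixed and $\eps$ is assumed to be small in terms of it. Implied constants may depend on $\kappa$. The symbol $o(1)$ stands for a quantity that tends to $0$ with $\eps$, uniformly in all other variables.

We put $\|t\|:=\dist(t,\Z)$ and $\e(t):=\exp(2\pi it)$ for $t\in\R$. The unit circle in $\C$ is denoted by $\Sone$, and lengths of its arcs are normalized so that the total length is $1$. The letters $p$ and $\ell$ denote rational primes, and all logarithms are natural. We use the Erd\H{o}s--Tur\'{a}n inequality \cite[Chapter~2, Theorem~2.5]{KN74} in the following form. If $X$ is a real random variable on a finite uniform probability space and $M$ is a positive integer, then
\begin{equation}\label{eq:ET}
\big|\PP(X\bmod 1\in I)-|I|\big|\ll\frac1M+\sum_{m=1}^{M}\frac{|\EE\,\e(mX)|}{m}
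\end{equation}
for every interval $I\subseteq\R/\Z$.


\section{Reduction of Theorem~\ref{theorem:main} to Proposition~\ref{proposition:main}}
\label{sec:reduction}

This section contains the thinning step, which follows the pattern of \cite[Section~3]{KS26}.

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Take $\zeta_1,\zeta_2,\zeta_3$, $q$, and $\mu$ from Proposition~\ref{proposition:main}. Partition the torus $\C/q\Z[i]$ into at most $(3q/\eps)^2$ squares of side at most $\eps/2$. Call $z,z'\in\C$ equivalent if, for each $j$, the points $\zeta_jz$ and $\zeta_jz'$ project to the same square. There are at most $(3q/\eps)^6$ equivalence classes, and we choose a representative of each. Since $q\theta\in\Z[i]$ and $|\theta|=1$ on the support of $\mu$, equivalent points satisfy
\begin{equation}\label{eq:net}
\|\Re(\theta\zeta_jz)-\Re(\theta\zeta_jz')\|<\eps
\end{equation}
for all such $\theta$ and all $j$.

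Now sample $\theta^{(1)},\ldots,\theta^{(N)}$ independently from $\mu$, where
\[ N:=\Big\lceil\frac{200}{\eps}\Big(6\log\frac{3q}{\eps}+1\Big)\Big\rceil\ll\eps^{-3-2\kappa}. \]
By \eqref{eq:hitting}, the probability that some representative $z'$ has $\theta^{(l)}\zeta_jz'\notin E_\eps$ for all $l$ and $j$ is at most
\[ \Big(\frac{3q}{\eps}\Big)^6\exp\Big(-\frac{\eps N}{200}\Big)<1. \]
Fix a sample for which this does not happen. By \eqref{eq:net}, every $z\in\C$ then has $\theta^{(l)}\zeta_jz\in E_{2\eps}$ for some $l$ and $j$. Hence $N(2\eps)\leq3N\ll\eps^{-3-2\kappa}$ for all small $\eps$. The theorem follows, because $\kappa\in(0,1)$ was arbitrary and $N(\eps)$ is nonincreasing in $\eps$.
\end{proof}


\section{Proof of Proposition~\ref{proposition:main}}
\label{sec:proposition}

We use the parameters
\begin{gather*}
T:=\eps^{-2-\kappa},\qquad \lambda:=\log T,\qquad L:=\lceil T^{\kappa/20}\rceil,\\
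Y:=T/\lambda^4,\qquad H:=\big\lceil\exp\big(\lambda(\log\lambda)^4\big)\big\rceil.
\end{gather*}
Note that $H$ exceeds any fixed power of $T$. Since $T^{-1/2}=\eps^{1+\kappa/2}$, inequality \eqref{eq:ET} gives the implication
\begin{equation}\label{eq:criterion}
\max_{1\leq m\leq T^{1/2}}|\EE\,\e(mX)|\leq T^{-1/2+o(1)}\quad\Longrightarrow\quad\PP(\|X\|<\eps)\geq\eps.
\end{equation}

For each $p\equiv1\pmod4$ fix a Gaussian prime $\gamma_p$ with $|\gamma_p|^2=p$ and put
\[ \theta_p:=\gamma_p/\gbar_p\in\Sone. \]
These numbers are multiplicatively independent, by unique factorization in $\Z[i]$. For a finite set $S$ of such primes write
\[ \theta_S:=\prod_{p\in S}\theta_p,\qquad h_S:=\prod_{p\in S}\gbar_p. \]
Then $h_S\theta_S$ is a Gaussian integer coprime to $h_S$.

Let $\cP$ be the set of primes $p\equiv1\pmod 4$ in $(T,2T]$ and put $r:=\card\cP$. Let $\cA$ and $\cB$ consist, respectively, of the smallest
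\[ a:=\lceil5\lambda\rceil\quad\text{and}\quad b:=\lceil\lambda(\log\lambda)^2\rceil \]
primes congruent to $1$ modulo $4$. The prime number theorem for arithmetic progressions shows that $\cA\subseteq\cB$ are disjoint from $\cP$ and that
\begin{equation}\label{eq:sizes}
r\asymp T/\lambda,\qquad \log|h_\cA|\ll\lambda\log\lambda,\qquad \log|h_\cB|\ll\lambda(\log\lambda)^3.
\end{equation}
The sets
\[ \Theta_\cA:=\{\theta_S:S\subseteq\cA\},\qquad\Theta_\cB:=\{\theta_S:S\subseteq\cB\} \]
have $2^a$ and $2^b$ elements.

We introduce three independent random rotations.
\begin{itemize}
\item Let $\theta:=\prod_{p\in\cP\cup\cB}\theta_p^{k_p}$, where the $k_p\in\Z$ are independent and $\PP(k_p=k)$ is proportional to $\exp(-|k|/L)$.
\item Let $\alpha:=\theta_S\sigma\sigma'\tau$, where a $4$-element set $S\subseteq\cP$ and elements $\sigma,\sigma'\in\Theta_\cA$, $\tau\in\Theta_\cB$ are chosen uniformly and independently.
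\item Let $\beta:=\theta_{p_1}\cdots\theta_{p_L}$, where $p_1,\ldots,p_L\in\cP$ are chosen uniformly and independently.
\end{itemize}
Define the \emph{length} of a product $\prod_{p\in\cP\cup\cB}\theta_p^{l_p}$ to be $\sum_p|l_p|$. Multiplication by a product $\omega$ of length at most $L$ changes each point mass of the law of $\theta$ by a factor of at most $\exp(1)$. Therefore
\begin{equation}\label{eq:invariance}
\PP(\omega\theta y\in U)\leq3\,\PP(\theta y\in U)\quad\text{for all } y\in\C,\ U\subseteq\C.
\end{equation}
Every value of $\alpha$ or $\beta$ has length at most $L$.

Finally, we measure divisibility by a function $\rho\colon\C\to[0,1]$. If $|y-u|\leq1/4$ for some, necessarily unique, $u\in\Z[i]$, we put
\[ \rho(y):=\frac1r\card\{p\in\cP:\gbar_p\mid u\}. \]
Otherwise we put $\rho(y):=0$.

\begin{lemma}\label{lemma:minor}
Suppose that $x\in\C$ satisfies $\rho((\tau-\tau')x)\leq T^{-1/4}$ for all distinct $\tau,\tau'\in\Theta_\cB$. Then $\PP(\alpha x\in E_\eps)\geq\eps$.
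\end{lemma}

\begin{lemma}\label{lemma:gap}
For every $y\in\C$ we have
\[ \PP\big(T^{-1/4}<\rho(\theta y)<1-T^{-1/8}\big)\leq\exp(-\lambda^2/10). \]
\end{lemma}

\begin{lemma}\label{lemma:major}
Suppose that $x\in\C$ satisfies $\rho((\tau-\tau')x)\geq1-T^{-1/8}$ for some distinct $\tau,\tau'\in\Theta_\cB$. Then we can write
\[ x=\frac{c}{D}+w,\qquad c\in\Z[i],\quad D\in\{1,2,\ldots,H\},\quad |w|\leq H, \]
where no rational prime divides both $c$ and $D$, and the set
\[ R:=\{p\in\cP: p\nmid D,\ \gbar_p\mid c\} \]
has at least $(1-2T^{-1/8})r$ elements. Moreover, $\PP(\beta x\in E_\eps)\geq\eps/4$ in each of the following cases:
\begin{itemize}
\item[(a)] $D$ has a prime factor larger than $Y$;
\item[(b)] $|w|\geq T^2$;
\item[(c)] $D=1$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{proposition:main}]
Put
\[ n:=\prod_{\ell\leq Y}\ell^{\lceil\lambda^2\rceil}. \]
Chebyshev's estimate gives $\log n\ll T/\lambda^2$. Since $H<2^{\lambda^2}$, the number $n$ is divisible by every positive integer $D\leq H$ with no prime factor larger than $Y$. Define
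\[ \zeta_1:=\frac{1+i\sqrt{4n^2-1}}{2n},\qquad\zeta_2:=\overline{\zeta_1},\qquad\zeta_3:=1. \]
These numbers have modulus $1$ and satisfy $\zeta_3=n(\zeta_1+\zeta_2)$.

Fix $z\in\C$ and write $x_j:=\theta\zeta_jz$. Call a value of $\theta$ \emph{regular} if
\[ \rho\big((\tau-\tau')x_j\big)\notin\big(T^{-1/4},1-T^{-1/8}\big) \]
for all $j$ and all distinct $\tau,\tau'\in\Theta_\cB$. Applying Lemma~\ref{lemma:gap} with $y=(\tau-\tau')\zeta_jz$, we see that $\theta$ is regular with probability at least
\[ 1-3\cdot4^b\exp(-\lambda^2/10)\geq\frac12. \]

For a deterministic $x\in\C$ let
\[ G(x):=\PP(\alpha x\in E_\eps)+\PP(\beta x\in E_\eps). \]
We claim that every regular value of $\theta$ satisfies
\begin{equation}\label{eq:claim}
G(x_1)+G(x_2)+G(x_3)\geq\eps/4.
\end{equation}
Suppose not. Then none of the points $x_j$ satisfies the hypothesis of Lemma~\ref{lemma:minor}. By regularity, all three satisfy the hypothesis of Lemma~\ref{lemma:major}. Write $x_j=c_j/D_j+w_j$ as in that lemma, and let $R_j$ be the corresponding sets of primes. None of the cases (a)--(c) can occur, so
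\[ D_j\mid n,\qquad|w_j|<T^2,\qquad D_j\neq1 \]
for $j=1,2,3$. Since $x_3=n(x_1+x_2)$, the Gaussian integer
\[ \xi:=n\frac{c_3}{D_3}-n^2\frac{c_1}{D_1}-n^2\frac{c_2}{D_2} \]
equals $n^2w_1+n^2w_2-nw_3$, and so
\[ |\xi|\leq3n^2T^2\leq\exp\big(O(T/\lambda^2)\big). \]
On the other hand, $\xi$ is divisible by $\gbar_p$ for each $p\in R_1\cap R_2\cap R_3$. There are at least $r/2$ such primes, so the product of these $\gbar_p$ has modulus at least $T^{r/4}$, whose logarithm is $\gg T$. It follows that $\xi=0$, and thus
\[ \frac{c_3}{D_3}=n\frac{c_1}{D_1}+n\frac{c_2}{D_2}\in\Z[i]. \]
This forces $D_3=1$, a contradiction, which proves \eqref{eq:claim}.

Averaging \eqref{eq:invariance} over $\omega=\alpha$ and over $\omega=\beta$, and using \eqref{eq:claim}, we obtain
\[ 6\sum_{j=1}^3\PP(x_j\in E_\eps)\geq\EE\sum_{j=1}^3G(x_j)\geq\frac\eps8. \]
Hence, with probability at least $\eps/144$, one of the points $\theta\zeta_jz$ lies in $E_\eps$.

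It remains to truncate the exponents. The probability that $|k_p|>3L\lambda$ for some $p\in\cP\cup\cB$ is at most $2(r+b)T^{-3}=o(\eps)$. Let $\mu$ be the law of $\theta$ conditioned on the complementary event. Then \eqref{eq:hitting} holds. Also, $q\theta\in\Z[i]$ on the support of $\mu$, where
\[ q:=\prod_{p\in\cP\cup\cB}p^{\lfloor3L\lambda\rfloor}. \]
By \eqref{eq:sizes} we have $\log q\ll L\lambda T$, so $\log q\leq\eps^{-2-2\kappa}$ for small $\eps$.
\end{proof}


\section{Proofs of Lemmas~\ref{lemma:minor} and~\ref{lemma:gap}}
\label{sec:minor}

\begin{proof}[Proof of Lemma~\ref{lemma:minor}]
Fix $1\leq m\leq T^{1/2}$. By \eqref{eq:criterion}, it is enough to prove that
\begin{equation}\label{eq:minorgoal}
\big|\EE\,\e\big(m\Re(\alpha x)\big)\big|^2\ll T^{-1}.
\end{equation}
For $y\in\C$ put
\[ \Phi(y):=\EE_{S,\sigma,\sigma'}\,\e\big(m\Re(\theta_S\sigma\sigma'y)\big). \]

Partition $\C/h_\cA^2\Z[i]$ into $O(|h_\cA|^4T^4)$ squares of diameter at most $T^{-2}$. Group the elements $\tau\in\Theta_\cB$ into nonempty classes $\mathcal{C}$ according to the square that contains $\tau x$. By \eqref{eq:sizes} there are at most $2^b/T$ classes. The Cauchy--Schwarz inequality gives
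\begin{align*}
\big|\EE\,\e\big(m\Re(\alpha x)\big)\big|^2
&\leq\sum_{\mathcal{C}}\frac{\card\mathcal{C}}{2^b}\,\EE_{S,\sigma,\sigma'}\Big|\EE_{\tau\in\mathcal{C}}\,\e\big(m\Re(\theta_S\sigma\sigma'\tau x)\big)\Big|^2\\
&=\sum_{\mathcal{C}}\frac{\card\mathcal{C}}{2^b}\,\EE_{\tau,\tau'\in\mathcal{C}}\,\Phi\big((\tau-\tau')x\big).
\end{align*}
The terms with $\tau=\tau'$ contribute the number of classes divided by $2^b$, which is at most $1/T$. If $\tau\neq\tau'$ lie in the same class, then $(\tau-\tau')x$ is within $T^{-2}$ of some $u\in h_\cA^2\Z[i]$. In that case $\rho(u)\leq T^{-1/4}$ by hypothesis, and
\[ \Phi\big((\tau-\tau')x\big)=\Phi(u)+O(T^{-1}). \]
So \eqref{eq:minorgoal} will follow once we show that $\Phi(u)\ll T^{-1}$ for each such $u$.

Write $u=h_\cA^2u_0$. Note that $h_\cA\sigma$ and $h_\cA\sigma'$ are Gaussian integers. Fix $S$ and let $h$ be the product of those $\gbar_p$, $p\in S$, that do not divide $u$. The numbers $m$, $h_\cA$, and $h_S\theta_S$ are coprime to $h_S$. Hence, for $v\in\Z[i]$, we have $m\theta_Su_0v\in\Z[i]$ if and only if $h\mid v$. Also, a complex number $\xi$ satisfies $\Re(\xi v')\in\Z$ for all $v'\in\Z[i]$ if and only if $\xi\in\Z[i]$. Consequently, the matrix
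\[ \Big(\e\big(m\Re(\theta_Su_0vv')\big)\Big)_{v,v'\in\Z[i]/h\Z[i]} \]
is well defined and its rows are distinct characters of $\Z[i]/h\Z[i]$. It has order $|h|^2$, so its operator norm is $|h|$. We apply the associated bilinear form to the laws of $h_\cA\sigma$ and $h_\cA\sigma'$ modulo $h$ and get
\begin{equation}\label{eq:bilinear}
\Big|\EE_{\sigma,\sigma'}\,\e\big(m\Re(\theta_S\sigma\sigma'u)\big)\Big|
\leq|h|\;\PP_{\sigma,\sigma'}\big(h\mid h_\cA(\sigma-\sigma')\big).
\end{equation}

Now we average the right-hand side over $S$. The event $\sigma=\sigma'$ contributes at most $(2T)^22^{-a}\ll T^{-1}$. Fix $\sigma\neq\sigma'$ and put $\Delta:=h_\cA(\sigma-\sigma')$. This is a nonzero Gaussian integer of modulus at most $2|h_\cA|$, so by \eqref{eq:sizes} it is divisible by $\gbar_p$ for only $O(\log\lambda)$ primes $p\in\cP$. Define
\[ W(p):=\begin{cases}
1&\text{if }\gbar_p\mid u,\\
\sqrt p&\text{if }\gbar_p\nmid u\text{ and }\gbar_p\mid\Delta,\\
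0&\text{otherwise.}
\end{cases} \]
Then $|h|\mathbf{1}_{h\mid\Delta}=\prod_{p\in S}W(p)$, while
\[ \frac1r\sum_{p\in\cP}W(p)\leq\rho(u)+O\Big(\frac{T^{1/2}\log\lambda}{r}\Big)\leq2T^{-1/4}. \]
Since $S$ is a uniformly random $4$-element subset of $\cP$, the average of $\prod_{p\in S}W(p)$ is $O(T^{-1})$. Together with \eqref{eq:bilinear}, this gives $\Phi(u)\ll T^{-1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:gap}]
Put $s:=\lceil\lambda\rceil$. For disjoint sets $V,S\subseteq\cP$ with $\card V=3s$ and $\card S=s$, let $U(V,S)$ be the set of points within distance $1/4$ of some $u\in\Z[i]$ such that
\[ \gbar_p\mid u\ \text{ for all }p\in V\qquad\text{and}\qquad\gbar_p\nmid u\ \text{ for all }p\in S. \]

We claim that, for a fixed $V$, the sets $\theta_SU(V,S)$ are pairwise disjoint. Suppose that $\theta_SU(V,S)$ meets $\theta_{S'}U(V,S')$. The corresponding Gaussian integers $u,u'$ satisfy $|\theta_Su-\theta_{S'}u'|\leq1/2$. Thus
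\[ h_Sh_{S'}(\theta_Su-\theta_{S'}u') \]
is a Gaussian integer divisible by $h_V$, and its modulus is at most $(2T)^s<T^{3s/2}\leq|h_V|$. It must vanish, so $\theta_Su=\theta_{S'}u'$. In lowest terms, the denominators of the two sides are $h_S$ and $h_{S'}$, up to units. Hence $S=S'$, as claimed.

Using \eqref{eq:invariance} with $\omega=\theta_S$, we deduce that
\[ \sum_S\PP\big(\theta y\in U(V,S)\big)\leq3\sum_S\PP\big(\theta y\in\theta_SU(V,S)\big)\leq3. \]
Summation over $V$ gives, with $\rho=\rho(\theta y)$,
\[ \EE\bigg[\binom{\rho r}{3s}\binom{(1-\rho)r}{s}\bigg]\leq3\binom{r}{3s}. \]
If $T^{-1/4}<\rho<1-T^{-1/8}$, then
\[ \binom{\rho r}{3s}\geq\Big(\frac{T^{-1/4}}{2}\Big)^{3s}\binom{r}{3s}
\quad\text{and}\quad
\binom{(1-\rho)r}{s}\geq\Big(\frac{T^{-1/8}r}{s}\Big)^s. \]
By Markov's inequality and \eqref{eq:sizes}, this event has probability at most
\[ 3\Big(\frac{8sT^{7/8}}{r}\Big)^s\leq3T^{-s/9}\leq\exp(-\lambda^2/10). \qedhere \]
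\end{proof}


\section{Proof of Lemma~\ref{lemma:major}}
\label{sec:major}

For a positive integer $D$ we consider the multiplicative group
\[ C_D:=\{\xi\in\Z[i]/D\Z[i]:\xi\overline{\xi}=1\}. \]
If $p\equiv1\pmod4$ does not divide $D$, then $\gbar_p$ is invertible modulo $D$, so $\theta_p$ can be reduced to an element of $C_D$. For a product $\omega$ of such numbers $\theta_p$ we denote its reduction by $\widetilde\omega$.

\begin{proof}[Proof of Lemma~\ref{lemma:major}]
We divide the proof into four steps.

\smallskip
\emph{Step 1: the decomposition.}
Write $(\tau-\tau')x=u+w_0$ with $u\in\Z[i]$ and $|w_0|\leq1/4$. The number $d:=h_\cB(\tau-\tau')$ is a nonzero Gaussian integer with $|d|\leq2|h_\cB|$, and
\[ x=\frac{h_\cB u}{d}+w,\qquad w:=\frac{h_\cB w_0}{d}. \]
Let $D$ be the least positive integer such that $c:=Dh_\cB u/d$ belongs to $\Z[i]$. Then no rational prime divides both $c$ and $D$, and $D$ divides $|d|^2$. By \eqref{eq:sizes} we have $|d|^2\leq H$ and $|w|\leq H$. Every $p\in\cP$ with $\gbar_p\mid u$ and $p\nmid|d|^2$ lies in $R$. Only $O((\log\lambda)^4)$ primes of $\cP$ divide $|d|^2$, so $\card R\geq(1-2T^{-1/8})r$.

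With probability at least $1-2LT^{-1/8}\geq1/2$, all primes $p_1,\ldots,p_L$ in the definition of $\beta$ lie in $R$. \emph{For the rest of the proof we condition on this event}, so that $p_1,\ldots,p_L$ are independent and uniform in $R$. It now suffices to show that $\PP(\beta x\in E_\eps)\geq\eps/2$ in each of the three cases.

The primes $p_1,\ldots,p_L$ are distinct outside an event of probability $O(L^2/r)=O(T^{-4/5})$. When they are distinct, $\beta c$ is a Gaussian integer congruent to $\widetilde\beta c$ modulo $D$, and so
\begin{equation}\label{eq:phase}
\Re(\beta x)\equiv\frac{\Re(c\widetilde\beta)}{D}+\Re(\beta w)\pmod1.
\end{equation}

\smallskip
\emph{Step 2: products of primes are spread out.}
Put
\[ K:=H^3,\qquad\nu:=\Big\lceil\frac{4\log H}{\lambda}\Big\rceil,\qquad\Lambda:=8\,\nu!\Big(\frac{2T}{\card R}\Big)^\nu. \]
Then $T^\nu\geq DK$ and $\nu\ll(\log\lambda)^4$. In particular, $2\nu\leq L$ and
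\[ 1\leq\Lambda\leq\exp\big(O((\log\lambda)^5)\big)=T^{o(1)}. \]
Let $\beta_1$ be the product of $\theta_p$ over $\nu$ independent uniform primes $p\in R$. We claim that
\begin{equation}\label{eq:spread}
\PP\big(\widetilde\beta_1=\xi,\ \beta_1\in I\big)\leq\frac{\Lambda}{DK}
\end{equation}
for every $\xi\in C_D$ and every arc $I\subseteq\Sone$ of length $1/K$.

Indeed, each value of $\beta_1$ has the form $g/\overline g$, where $g$ is a product of $\nu$ Gaussian primes $\gamma_p$ and $|g|^2\leq(2T)^\nu$. Suppose that two distinct values $g_1/\overline{g_1}$ and $g_2/\overline{g_2}$ have the same reduction modulo $D$. Then $g_1\overline{g_2}-\overline{g_1}g_2$ is a nonzero multiple of $D$, so
\[ \Big|\frac{g_1}{\overline{g_1}}-\frac{g_2}{\overline{g_2}}\Big|\geq\frac{D}{(2T)^\nu}. \]
Hence $I$ contains at most $1+2\pi(2T)^\nu/(DK)\leq8(2T)^\nu/(DK)$ values with reduction $\xi$. Each value has probability at most $\nu!/(\card R)^\nu$, and \eqref{eq:spread} follows.

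For a character $\psi$ of $C_D$ and $k\in\Z$ define
\[ \varphi(\psi,k):=\EE_{p\in R}\,\psi(\widetilde\theta_p)\,\theta_p^k. \]
Let $\beta_2$ be an independent copy of $\beta_1$, and consider the Fej\'{e}r kernel
\[ F(\e(t)):=\sum_{|k|<2K}\Big(1-\frac{|k|}{2K}\Big)\e(kt)\ll\frac{K}{1+K^2\|t\|^2}. \]
Orthogonality of characters gives
\[ \sum_\psi\sum_{|k|\leq K}|\varphi(\psi,k)|^{2\nu}
\leq2\card C_D\cdot\EE\Big[\mathbf{1}_{\widetilde\beta_1=\widetilde\beta_2}\,F(\beta_1/\beta_2)\Big]. \]
Condition on $\beta_2$ and split $\Sone$ into $K$ arcs of equal length. By \eqref{eq:spread}, the last expectation is $O(\Lambda/D)$. Using Lemma~\ref{lemma:circle}(i), $|\varphi|\leq1$, and $L\geq2\nu$, we conclude that
\begin{equation}\label{eq:moment}
\sum_\psi\sum_{|k|\leq K}|\varphi(\psi,k)|^{L}\ll\Lambda\log(2D)\leq T^{o(1)}.
\end{equation}

\smallskip
\emph{Step 3: cases \textup{(a)} and \textup{(b)}.}
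Fix $1\leq m\leq T^{1/2}$ and take the Fourier expansions
\[ \e\Big(\frac{m\Re(c\xi)}{D}\Big)=\sum_\psi A(\psi)\psi(\xi),\qquad
\e\big(m\Re(\omega w)\big)=\sum_{k\in\Z}B(k)\omega^k \]
on $C_D$ and on $\Sone$. All coefficients have modulus at most $1$. By Lemma~\ref{lemma:bessel}(i),
\[ \sum_{|k|>K}|B(k)|\ll\frac{TH^2}{K}\ll T^{-1}. \]
We insert \eqref{eq:phase}, truncate the second expansion to $|k|\leq K$, and then expand the first factor. The independence of $p_1,\ldots,p_L$ gives
\[ \EE\,\e\big(m\Re(\beta x)\big)=\sum_\psi\sum_{|k|\leq K}A(\psi)B(k)\varphi(\psi,k)^L+O(T^{-4/5}). \]
Hence, by \eqref{eq:moment},
\[ \big|\EE\,\e\big(m\Re(\beta x)\big)\big|\leq T^{o(1)}\max_\psi|A(\psi)|\,\max_k|B(k)|+O(T^{-4/5}). \]

In case (a), let $\ell>Y$ be a prime factor of $D$. It divides neither $m$ nor $c$, so it does not divide $mc$. Lemma~\ref{lemma:circle}(ii) gives $A(\psi)\ll Y^{-1/2}=T^{-1/2}\lambda^2$ for all $\psi$. In case (b), Lemma~\ref{lemma:bessel}(i) gives $B(k)\ll T^{-2/3}$ for all $k$. In both cases \eqref{eq:criterion} applies and yields $\PP(\beta x\in E_\eps)\geq\eps$.

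\smallskip
\emph{Step 4: case \textup{(c)}.}
Now $D=1$, and by Step~3 we may assume that $|w|<T^2$. We will show that $\beta$ is very well distributed on $\Sone$. Write $\varphi(k):=\EE_{p\in R}\,\theta_p^k$.

By \eqref{eq:spread}, the probability that $\beta_1$ lies in a given arc of length $t\geq1/K$ is at most $2\Lambda t$. Let $1\leq k\leq T^3$ and put $\delta:=1/(4\Lambda)$. Choose $\omega_0\in\Sone$ with $\varphi(k)^\nu=|\varphi(k)|^\nu\omega_0$, and let $J$ be the arc of length $\delta$ centered at $\omega_0$. The set $\{\omega:\omega^k\in J\}$ consists of $k$ arcs of length $\delta/k\geq1/K$, so $\PP(\beta_1^k\in J)\leq2\Lambda\delta=1/2$. Therefore
\[ |\varphi(k)|^\nu=\EE\Re\big(\beta_1^k\,\overline{\omega_0}\big)\leq\frac12+\frac12\cos(\pi\delta)\leq1-\delta^2. \]
Since $\delta^2/\nu\geq T^{-o(1)}$ and $L\geq T^{\kappa/20}$, it follows that
\[ |\EE\beta^k|=|\varphi(k)|^L\leq\exp(-\delta^2L/\nu)\leq T^{-4}. \]
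Inequality \eqref{eq:ET} with $M=\lfloor T^3\rfloor$ now shows that $\PP(\beta\in I)$ differs from the length of $I$ by $O(T^{-3})$ for every arc $I\subseteq\Sone$.

By Lemma~\ref{lemma:bessel}(ii), the set $\{\omega\in\Sone:\omega w\in E_\eps\}$ is a disjoint union of $O(T^2)$ arcs of total length at least $2\eps/\pi$. Recalling \eqref{eq:phase} and $T^{-4/5}=o(\eps)$, we obtain
\[ \PP(\beta x\in E_\eps)\geq\frac{2\eps}{\pi}-O(T^{-1})-O(T^{-4/5})\geq\frac\eps2. \qedhere \]
\end{proof}

The exponent $3$ in Theorem~\ref{theorem:main} arises as follows. Square-root cancellation modulo a prime $\ell$ detects an interval of length $\eps$ only when $\ell$ exceeds roughly $\eps^{-2}$. All smaller primes are absorbed into $n$, and $\log q$ has to exceed $\log n$. Thinning then costs one more factor of $1/\eps$.


\appendix

\section{Auxiliary lemmas}

Here we collect the standard estimates used in Section~\ref{sec:major}. The only deep input is the following consequence of the Riemann hypothesis for curves over finite fields. If $\ell$ is an odd prime, $\psi$ is any character of $C_\ell$, and $\chi$ is a nontrivial additive character of $\Z[i]/\ell\Z[i]$, then
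\begin{equation}\label{eq:weil}
\Big|\sum_{\xi\in C_\ell}\psi(\xi)\chi(\xi)\Big|\leq2\sqrt\ell.
\end{equation}
For $\ell\equiv1\pmod4$ we have $C_\ell\cong\F_\ell^\times$, and the sum takes the form $\sum_{y\neq0}\psi(y)\e((c_1y+c_2y^{-1})/\ell)$ with $(c_1,c_2)\neq(0,0)$. This is a Gauss sum or a twisted Kloosterman sum, and \eqref{eq:weil} is Weil's bound \cite{Wei48}; see also \cite[Chapter~11]{IK04}. For $\ell\equiv3\pmod4$ the group $C_\ell$ consists of the elements of norm $1$ in $\F_{\ell^2}$, and \eqref{eq:weil} is a theorem of Li \cite{Li92}.

\begin{lemma}\label{lemma:circle}
Let $D$ be a positive integer.
\begin{itemize}
\item[(i)] We have $\card C_D\ll D\log(2D)$.
\item[(ii)] Suppose that an odd prime $\ell$ divides $D$ but does not divide $c\in\Z[i]$. Then every character $\psi$ of $C_D$ satisfies
\[ \EE_{\xi\in C_D}\,\psi(\xi)\,\e\Big(\frac{\Re(c\xi)}{D}\Big)\ll\ell^{-1/2}. \]
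\end{itemize}
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, $C_D$ is the product of the groups $C_{\ell^f}$ over the prime powers $\ell^f$ exactly dividing $D$. For odd $\ell$, the nonsingular conic $X_1^2+X_2^2=1$ has $\ell\pm1$ points over $\F_\ell$. By Hensel's lemma, each has $\ell^{f-1}$ lifts to $C_{\ell^f}$. For $\ell=2$, one of the two coordinates is odd and has at most four possible values once the other is given, so $\card C_{2^f}\leq8\cdot2^f$. Thus
\[ \card C_D\leq8D\prod_{\ell\mid D}\Big(1+\frac1\ell\Big)\leq8D(1+\log D), \]
which proves (i).

The average in (ii) also factors over prime powers. Each factor has the same form, with $c$ multiplied by an integer coprime to the relevant prime, and has modulus at most $1$. So we may assume that $D=\ell^f$. The case $f=1$ follows from \eqref{eq:weil}.

Let $f\geq2$. The elements $1+it\ell^{f-1}$, $t\in\Z/\ell\Z$, form a subgroup of $C_D$, on which $\psi$ is given by $t\mapsto\e(c_0t/\ell)$ for some $c_0\in\Z$. Replacing $\xi$ by $\xi(1+it\ell^{f-1})$ multiplies the summand by $\e(t(c_0-\Im(c\xi))/\ell)$. After averaging over $t$, only those $\xi$ with $\Im(c\xi)\equiv c_0\pmod\ell$ remain. Since $\ell\nmid c$, this congruence defines a line in $\F_\ell^2$, which meets the conic in at most two points. Hence the average has modulus at most $2/(\ell-1)$.
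\end{proof}

\begin{lemma}\label{lemma:bessel}
Let $w\in\C$.
\begin{itemize}
\item[(i)] The Fourier coefficients $B(k)$ of the function $\omega\mapsto\e(\Re(\omega w))$ on $\Sone$ satisfy
\[ B(k)\ll(1+|w|)^{-1/3}\ \text{ for all }k,\qquad B(k)\ll\frac{(1+|w|)^2}{k^2}\ \text{ for }k\neq0. \]
\item[(ii)] The set $\{\omega\in\Sone:\omega w\in E_\eps\}$ is a disjoint union of $O(1+|w|)$ arcs of total length at least $2\eps/\pi$.
\end{itemize}
\end{lemma}

\begin{proof}
Both claims are clear for $w=0$, and by rotating we may assume that $w>0$. Then
\[ B(k)=\int_0^1\e\big(w\cos(2\pi t)-kt\big)\,\textup{d}t. \]
Split $[0,1]$ into five intervals, on each of which either the second or the third derivative of the phase has modulus $\gg w$. Van der Corput's lemma \cite[Chapter~VIII, Proposition~2]{Ste93} and the trivial bound $|B(k)|\leq1$ give the first estimate in (i). The second follows by integrating by parts twice.

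For (ii), the function $t\mapsto w\cos(2\pi t)$ has two intervals of monotonicity on $[0,1]$, which bounds the number of arcs. It pushes the uniform measure forward to a measure with density at least $1/(\pi w)$ on $(-w,w)$. It remains to note that $\{y\in[0,w):\|y\|<\eps\}$ has measure at least $\eps w$. Indeed, this measure is at least $\min(w,\eps)$ when $w\leq1$, and at least $2\eps\lfloor w\rfloor$ when $w\geq1$.
\end{proof}


\end{document}
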